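\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Step}[2]{\medskip\noindent\textbf{Step #1.} #2\par\nopagebreak\smallskip}

\begin{document}

\title[Specialization of bimeromorphic types]{Specialization of bimeromorphic types in arbitrary Kodaira dimension}
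\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how bimeromorphic types behave under specialization in smooth locally Fujiki families, with no assumption on the Kodaira dimension. The analogue of the Kontsevich--Tschinkel theorem is false for compact K\"ahler manifolds in every dimension at least three. We prove that it fails for exactly one reason: an affine bundle can degenerate to its underlying vector bundle. The equivalence relation generated by this operation and by bimeromorphisms does specialize, and it is the finest one that does. In particular, bimeromorphic types specialize in all smooth locally Moishezon families. The main tool is a specialization map defined for arbitrary degenerations of compact complex manifolds. We also show that a smooth locally Moishezon family of rational manifolds is locally fiberwise bimeromorphic to a trivial family, after a finite base change and multiplication by one projective line.
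\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Suppose that two smooth families over a curve have bimeromorphic general fibers. Are their special fibers bimeromorphic? For algebraic families, M. Kontsevich--Y. Tschinkel answered this question, building on J. Nicaise--E. Shinder \cite{NS19}.

\begin{thm}[{\cite[Theorem 1]{KT19}}]\label{KT}
In characteristic zero, two smooth proper schemes over a smooth connected curve with birational generic fibers have birational fibers over every closed point.
\end{thm}

J. Nicaise--J. C. Ottem \cite[Theorem 4.1.1]{NO21} showed that, over any Noetherian base of characteristic zero, the locus of geometrically birational fibers is a countable union of closed sets. Over a complex curve this is a dichotomy: the locus is at most countable, or it is the whole base.

Less is known in the analytic category. K. Timmerscheidt \cite{Ti82} proved that rationality specializes in smooth families of Moishezon threefolds. J. Chen--S. Rao--I-H. Tsai \cite{CRT25} took up the general problem. They proved the dichotomy for locally Moishezon families whose fibers have canonical singularities and non-negative Kodaira dimension, and announced results for certain locally Fujiki families. Rao--K. Wang \cite[Theorem 1.7]{RW26} proved it for a smooth Fujiki family compared with a fixed non-uniruled manifold. Following T. Matsusaka--D. Mumford \cite{MM64}, these works show that a bimeromorphic map of total spaces cannot contract the special fiber. For uniruled fibers it can. Both this limitation and the lack of an analytic specialization morphism are pointed out in \cite[Section 1]{CRT25}.

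In this paper we construct an analytic specialization map and solve the problem for all smooth locally Fujiki families. The answer differs from the algebraic one.

\subsection{Conventions for concepts and notations}
A \emph{variety} is a reduced, irreducible, second countable complex space. \emph{General} means outside a proper closed analytic subset. A \emph{family} is a proper surjective holomorphic map $\cX\to S$ from a variety to a connected smooth curve, with irreducible general fiber. It is flat, and we write $X_t$ for its fibers. It is \emph{smooth} if it is a submersion. The letter $\Delta$ denotes a disc.

A proper morphism is \emph{Fujiki} if its source is a meromorphic image, over the base, of a space that is proper and locally K\"ahler over the base; these are the $\mathcal C$-morphisms of \cite{Fu84}. A family is \emph{locally Fujiki} if this holds locally on $S$. K\"ahler families and locally Moishezon families are examples.

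We write $\PP(E)$ for the bundle of lines in a vector bundle $E$, and $M\sim M'$ if $M$ and $M'$ are bimeromorphic. A compact variety is \emph{ruled} if it is bimeromorphic to some $\PP(E)$ with $\operatorname{rk}E\geq 2$.

\subsection{The main results on specialization of bimeromorphic types}
Consider an exact sequence of holomorphic vector bundles on a variety $T$:
\begin{equation}\label{ext}
0\longrightarrow V\longrightarrow E\stackrel{\varepsilon}{\longrightarrow}\cO_T\longrightarrow 0 .
\end{equation}
Then $\PP(E)$ compactifies the affine bundle $\varepsilon^{-1}(1)$ fiberwise, and $\PP(V\oplus\cO)$ compactifies its vector bundle of translations.

\begin{defn}\label{def-aff}
\emph{Affine equivalence}, written $\approx$, is the equivalence relation on compact varieties generated by $\sim$ and by the \emph{moves} $\PP(E)\approx\PP(V\oplus\cO)$, for all sequences \eqref{ext} with $T$ compact.
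\end{defn}

\begin{thm}[= Theorem \ref{main} + Proposition \ref{finest} + Example \ref{counter}]\label{intro-main}
\leavevmode
\begin{enumerate}[\rm(1)]
\item Let $\cX\to S$ and $\cY\to S$ be smooth locally Fujiki families. Then
\[
U_a:=\{t\in S: X_t\approx Y_t\}
\]
is at most countable or equal to $S$.
\item Among the equivalence relations on manifolds of Fujiki class $\mathcal C$ that are implied by $\sim$ and satisfy this dichotomy, affine equivalence is the finest.
\item For every $n\geq 3$ there are two smooth K\"ahler families of $n$-folds over $\Delta$, bimeromorphic over $\Delta$ and isomorphic over $\Delta\setminus\{0\}$, whose central fibers are not bimeromorphic.
\end{enumerate}
\end{thm}

Thus Theorem \ref{KT} is false for K\"ahler manifolds, and the moves of Definition \ref{def-aff} account for the whole failure. When the moves cannot change the bimeromorphic type, the exact analogue holds.

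\begin{cor}[= Corollary \ref{cor-main}]\label{intro-cor}
Let $\cX\to S$ and $\cY\to S$ be smooth locally Fujiki families with $X_t\sim Y_t$ for uncountably many $t$. Then $X_s\sim Y_s$ whenever $X_s$ is Moishezon, or is not ruled, or has dimension at most two.
\end{cor}

For smooth families this removes the hypothesis on the Kodaira dimension from \cite{CRT25}. It contains \cite[Theorem 1.7]{RW26}, and it shows that rationality specializes in smooth locally Moishezon families of every dimension.

The local result behind Theorem \ref{intro-main} needs no K\"ahler or Fujiki hypothesis. Let $\mathbf A_n$ be the free abelian group on the affine equivalence classes $[M]$ of compact varieties of dimension $n$.

\begin{thm}[= Theorem \ref{vol}]\label{intro-vol}
Every family $\cX\to\Delta$ of relative dimension $n$ has a class $\Vol(\cX)\in\mathbf A_n$, which depends only on the bimeromorphic type of $\cX$ over the germ $(\Delta,0)$ and equals $[X_0]$ if $X_0$ is smooth. Hence any two smooth families that are bimeromorphic over $\Delta$ have affinely equivalent central fibers.
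\end{thm}

The formula for $\Vol$ is modeled on the motivic nearby fiber of J. Denef--F. Loeser \cite{DL01} and on its birational version \cite[Section 5]{KT19}. The use of weak factorization comes from \cite{NS19, KT19}. In the algebraic proof, the new terms produced by a blow-up cancel because vector bundles are generically trivial. This is false on a non-algebraic manifold. What remains true is that the new terms are affine bundles \emph{under one and the same vector bundle}. For Moishezon families our computation reduces to the algebraic one.

To pass from fibers to total spaces we use Fujiki's compactness theorems. For a single bimeromorphic map this idea appears in \cite{Ti82, dFF13, CRT25}. Here we must put a whole chain of moves into a family, including the auxiliary manifolds and the extension classes.

Theorem \ref{main} also allows arbitrary singularities along a Moishezon subspace, provided the fiber itself is not Moishezon. We do not treat other singular fibers, so our results do not contain the singular case of \cite{CRT25}. Some restriction is necessary, by B. Totaro's examples \cite{To16}.

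\subsection{The main result on fiberwise bimeromorphism}
A bimeromorphic map over $S$ is \emph{fiberwise bimeromorphic} if it induces a bimeromorphic map on every fiber. In \cite{CRT25}, the bimeromorphisms of special fibers come from such maps. Neither Theorem \ref{KT} nor Corollary \ref{intro-cor} provides this. For rational fibers we recover it at the cost of one projective line.

\begin{thm}[= Corollary \ref{cor-fib}]\label{intro-fib}
Let $\cX\to S$ be a smooth locally Moishezon family of $n$-folds with uncountably many rational fibers. For every $s\in S$ there is a nonconstant holomorphic map $(\Delta,0)\to(S,s)$ such that $(\cX\times_S\Delta)\times\PP^1$ is fiberwise bimeromorphic to $\PP^{n+1}\times\Delta$.
\end{thm}

We do not know whether the factor $\PP^1$ can be omitted.

\subsection{Organization of the paper}
Section \ref{s-pre} collects the properties of affine equivalence and the theorems that we quote. Section \ref{s-vol} constructs the specialization map. Section \ref{s-fujiki} proves the dichotomy, and Section \ref{s-sharp} shows that it is optimal. Section \ref{s-fib} proves Theorem \ref{intro-fib}.

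\section{Preliminaries: affine equivalence, factorization and Douady spaces}\label{s-pre}

We use Hironaka's resolution, elimination of indeterminacy and flattening theorems \cite{Hi64, Hi75} without further mention. Resolutions are chosen to be isomorphisms over the smooth locus.

\subsection{Affine equivalence}
Two vector bundles are \emph{meromorphically isomorphic} if there is a meromorphic homomorphism between them that is generically invertible. Their projectivizations are then bimeromorphic. In particular, twisting $V$ by a Cartier divisor does not change the bimeromorphic type of $\PP(V\oplus\cO)$. If the affine bundle in \eqref{ext} has a meromorphic section, then $\PP(E)\sim\PP(V\oplus\cO)$.

\begin{lemma}\label{torsor}
Let $0\to V\to E\to Q\to 0$ be an exact sequence of vector bundles on a compact variety $T$, and let $q$ be a meromorphic section of $Q$. Let $M\subseteq\PP(E\oplus\cO)$ be the closure of the inverse image of $q$ in $E$, taken over the locus where $q$ is holomorphic. Then $M\approx\PP(V\oplus\cO)$.
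\end{lemma}

\begin{proof}
After a modification of $T$, the section $(q,1)$ spans a line subbundle $L\subseteq Q\oplus\cO$, which is meromorphically trivial. Let $E'\subseteq E\oplus\cO$ be its inverse image. Then $M\sim\PP(E'\otimes L^{-1})$, and $E'\otimes L^{-1}$ is an extension of $\cO$ by $V\otimes L^{-1}$.
\end{proof}

\begin{lemma}\label{rigid}
Let $M\approx M'$. If $M$ is Moishezon, or is not ruled, or has dimension at most two, then $M\sim M'$.
\end{lemma}

\begin{proof}
The hypotheses are bimeromorphically invariant, so it suffices to treat one move. We may assume $V\neq 0$. Then $M$ is ruled, and in the two remaining cases $T$ is Moishezon. On a projective model of $T$, all vector bundles are algebraic and hence meromorphically trivial. So both sides of the move are bimeromorphic to $T\times\PP^{\operatorname{rk}V}$.
\end{proof}

For a reduced compact space $F$ of pure dimension $n$, let $[F]\in\mathbf A_n$ be the sum of the classes of its irreducible components.

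Two families over $\Delta$ are \emph{affinely equivalent over $\Delta$} if they are joined by a chain of bimeromorphic maps over $\Delta$ and of moves between $\PP(\cE)$ and $\PP(\cV\oplus\cO)$, where \eqref{ext} is now a sequence on the total space of a family $\cT\to\Delta$. Their general fibers are then affinely equivalent.

\subsection{Weak factorization}
A family $t\colon\cX\to\Delta$ is an \emph{nc model} if $\cX$ is smooth and $(X_0)_{\rm red}$ has normal crossings, not necessarily simple. A submanifold \emph{has normal crossings with} $(X_0)_{\rm red}$ if, in suitable local coordinates, it is a coordinate subspace and $(X_0)_{\rm red}$ is a union of coordinate hyperplanes. We need the extension of \cite{AKMW02} to complex analytic germs, due to D. Abramovich--M. Temkin, with the central fiber as boundary.

\begin{thm}[{\cite[\S\S 1.2, 1.4, 1.6]{AT19}}]\label{WF}
Let two nc models be bimeromorphic over $\Delta$. After shrinking $\Delta$ around $0$, they are joined by a finite chain of nc models in which each step, or its inverse, is the blow-up of a submanifold having normal crossings with the reduced central fiber.
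\end{thm}

The theorem is stated in \cite{AT19} for the blow-up of an ideal. The form above follows because, by Hironaka's Chow lemma and resolution, some third nc model is a blow-up of both.

\subsection{Relative Douady spaces}
After restriction to relatively compact open subsets of the base, Fujiki morphisms are stable under taking closed subspaces, fiber products and meromorphic images, and under composition with a projective morphism to the source \cite{Fu78, Fu82}.

\begin{thm}[{\cite{Fu79, Fu84}}]\label{Fujiki}
Let $\mathcal P\to\Delta$ be a Fujiki morphism and let $\Delta''\Subset\Delta$ be a disc. The reduced relative Douady space of $\mathcal P$ over $\Delta''$ has at most countably many irreducible components. Each of them is proper over $\Delta''$, and is again Fujiki over $\Delta''$.
\end{thm}

\section{The specialization map for arbitrary degenerations}\label{s-vol}

\subsection{The class of an nc model}
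Let $t\colon\cX\to\Delta$ be an nc model of relative dimension $n$, and put $D=(X_0)_{\rm red}$. For $k\geq 1$, let $D^{(k)}$ be the space of pairs $(x,I)$, where $x\in D$ and $I$ is a set of $k$ local branches of $D$ at $x$. It is a compact manifold of dimension $n+1-k$, immersed in $\cX$. Its normal bundle is $L_I=\bigoplus_{i\in I}L_i$, where $L_i$ is the normal line of the branch $i$.

Let $x_i$ be a local equation of the branch $i$, and write $t=g\prod_{i\in I}x_i^{m_i}$ with $g$ not divisible by any of these $x_i$. The leading term
\[
\tau=g|_{D^{(k)}}\cdot\prod_{i\in I}(dx_i)^{m_i}
\]
is a well-defined holomorphic function on the total space of $L_I$.

A \emph{flagged stratum} is a connected component $W$ of the finite unramified cover of some $D^{(k)}$ whose points are the pairs $(x,I)$ together with an ordered partition of $I$ into nonempty blocks. Let $l(W)$ be the number of blocks, and let
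\[
F_W=\overline{\{\tau=1\}}\subseteq\PP(L_I|_W\oplus\cO).
\]
This is a compact space of pure dimension $n$, and each of its components dominates $W$. Define
\begin{equation}\label{def-vol}
\Vol(\cX)=\sum_W(-1)^{l(W)-1}[F_W]\in\mathbf A_n .
\end{equation}

For a set with $k\geq1$ elements one has
\begin{equation}\label{partitions}
\sum_{\text{ordered partitions}}(-1)^{l-1}=(-1)^{k-1}.
\end{equation}
Indeed, ordering the coordinates decomposes $\mathbb R^k$ into open cells, one of dimension $l$ for each ordered partition with $l$ blocks. So if $D$ has simple normal crossings, \eqref{def-vol} is the usual alternating sum over the strata. The partitions serve only to handle the monodromy of the branches.

\subsection{Invariance under blow-ups}

\begin{prop}\label{blowup}
Let $\mu\colon\cX'\to\cX$ be the blow-up of a submanifold $Z$ having normal crossings with $D$. Then $\Vol(\cX')=\Vol(\cX)$.
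\end{prop}

\begin{proof}
We may assume that $Z$ is connected, of codimension $c\geq 2$. At a point of $Z$, let $A$ be the set of branches of $D$ containing $Z$. Its cardinality $a$ is constant along $Z$. The branches of $D'=(X'_0)_{\rm red}$ are the strict transforms of those of $D$ and, if $a\geq 1$, the exceptional divisor, which we label by $e$.

\Step{1}{The strata not involving $e$.}
These are exactly the strict transforms $W'$ of the flagged strata $W$ of $\cX$ that do not map into $Z$. Away from $Z$, the differential of $\mu$ identifies the two normal bundles and the two functions $\tau$. Thus $[F_{W'}]=[F_W]$, and the signs agree. A flagged stratum of $\cX$ maps into $Z$ only if $c=a$ and $I\supseteq A$. This proves the proposition when $a=0$. Assume from now on that $a\geq1$.

\Step{2}{The remaining strata.}
Consider the compact manifold of pairs $(z,B)$, where $z\in Z$ and $B$ is a possibly empty set of branches at $z$, disjoint from $A$. Every remaining stratum of $\cX$ or $\cX'$ lies over a connected component $C$ of this manifold. We fix $C$ and compare the contributions over it.

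The monodromy along $C$ is a finite group $G$ acting on $A$ and on $B$. A finite $G$-set $\Omega$ determines an unramified cover $C_\Omega\to C$. Pulling back from $D^{(a+|B|)}$, we obtain on $C$ the bundle $L_{A\sqcup B}$, a function $\tau_C$ on it, and the compact space $F_C=\overline{\{\tau_C=1\}}$. For $J\subseteq A$ put
\[
N_J=\ker\big(N_{Z/\cX}\to L_J\big),
\]
which has rank $c-|J|$. The bundle $N_A$ is defined on $C$ itself, and $N_J$ is defined on any cover that singles out $J$. Set
\[
\Phi(\Omega)=\big[\PP(N_A\oplus\cO)\times_C F_C\times_C C_\Omega\big]\in\mathbf A_n .
\]
This is additive for disjoint unions of $G$-sets.

Let $\Omega_l$ be the $G$-set of ordered partitions of $A\sqcup B$ into $l$ blocks if $c=a$, and let $\Omega_l=\emptyset$ if $c>a$. Since $N_A=0$ when $c=a$, the strata of $\cX$ over $C$ contribute $\sum_l(-1)^{l-1}\Phi(\Omega_l)$.

Let $\Omega'_l$ be the $G$-set of pairs consisting of a subset $J\subseteq A$ with $N_J\neq0$ and an ordered partition of $\{e\}\sqcup J\sqcup B$ into $l$ blocks. The strata of $\cX'$ over $C$ with $l$ blocks are the bundles $W'=\PP(N_J)$ over the components of $C_{\Omega'_l}$. We claim that they contribute $(-1)^{l-1}\Phi(\Omega'_l)$.

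The normal bundle of $W'$ is $\cO(-1)\oplus(L_J\otimes\cO(1))\oplus L_B$. A point of it consists of a line $\lambda\subseteq N_J$, a vector $v\in\lambda$, a linear map $\phi\colon\lambda\to L_J$ and a vector $w\in L_B$. The rule
\[
(\lambda,v,\phi,w)\longmapsto(v,\phi(v),w)
\]
is an isomorphism from the locus $v\neq0$ onto the locus $v\neq 0$ in $N_J\oplus L_J\oplus L_B$. The surjection $N_J\to L_{A\setminus J}$ gives an exact sequence
\begin{equation}\label{key}
0\longrightarrow N_A\longrightarrow N_J\oplus L_J\oplus L_B\longrightarrow L_{A\sqcup B}\longrightarrow0 .
\end{equation}
The function $\tau$ of $W'$ is the pull-back of $\tau_C$ under these maps. To check this, write $t=g\prod_{i\in A\sqcup B}x_i^{m_i}$. In a chart of the blow-up we have $x_i=\rho x_i'$ for $i\in A$, where $\rho$ is an equation of the exceptional divisor. The stratum $W'$ is cut out by $\rho$, the $x'_i$ with $i\in J$, and the $x_j$ with $j\in B$. So the leading term of $t$ along it is
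\[
g|_C\cdot\prod_{i\in A}(\rho x_i')^{m_i}\prod_{j\in B}x_j^{m_j}.
\]
Here $\rho x_i'$ is the $i$-th coordinate of $\phi(v)$ for $i\in J$, and of the image of $v$ in $L_{A\setminus J}$ for $i\in A\setminus J$, as required.

Therefore $F_{W'}$ is, component by component, bimeromorphic to the compactified inverse image of $\{\tau_C=1\}$ under the surjection in \eqref{key}. No component is lost in the locus $v=0$: this locus misses the inverse image if $J\neq A$, and is nowhere dense in it if $J=A$ and $N_A\neq 0$. The kernel in \eqref{key} is $N_A$ \emph{for every $J$}. The claim now follows from Lemma \ref{torsor}, applied on each component of $F_C\times_CC_{\Omega'_l}$ to the tautological meromorphic section of $L_{A\sqcup B}$.

\Step{3}{Cancellation.}
It remains to prove the equality of virtual $G$-sets
\begin{equation}\label{Gsets}
\sum_l(-1)^{l-1}\Omega'_l=\sum_l(-1)^{l-1}\Omega_l .
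\end{equation}
By Burnside's theorem, a virtual $G$-set is determined by its numbers of $H$-fixed points, for all subgroups $H\subseteq G$. Put $a'=|A/H|\geq1$ and $b'=|B/H|$. An $H$-fixed subset is a union of orbits, and an $H$-fixed ordered partition is an ordered partition of the set of orbits. By \eqref{partitions}, the left side of \eqref{Gsets} thus has
\[
\sum_{J'}(-1)^{|J'|+b'}
\]
fixed points. Here $J'$ runs over all subsets of $A/H$ if $c>a$, and over the proper subsets if $c=a$. The sum is $0$ in the first case and $(-1)^{a'+b'-1}$ in the second. By \eqref{partitions} again, the right side has the same number of fixed points.
\end{proof}

\subsection{The specialization theorem}
Any family $\cX\to\Delta$ is bimeromorphic to an nc model over a smaller disc. Define $\Vol(\cX)$ to be the class of such a model.

\begin{thm}\label{vol}
The class $\Vol(\cX)$ is independent of the model, and has the following properties.
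\begin{enumerate}[\rm(i)]
\item If $\cX$ and $\cY$ are affinely equivalent over $\Delta$, for instance bimeromorphic over $\Delta$, then $\Vol(\cX)=\Vol(\cY)$.
\item If $X_0$ is smooth, then $\Vol(\cX)=[X_0]$.
\item If $X_0$ is a variety and every component of its singular locus is Moishezon, then $\Vol(\cX)-[X_0]$ is an integral combination of Moishezon classes.
\end{enumerate}
\end{thm}

\begin{proof}
Independence of the model and bimeromorphic invariance follow from Theorem \ref{WF} and Proposition \ref{blowup}.

For a move over $\Delta$ we may assume that $\cT$ is an nc model. Then $\PP(\cE)$ and $\PP(\cV\oplus\cO)$ are nc models, and their flagged strata are the pull-backs of the flagged strata $W$ of $\cT$. The corresponding terms of \eqref{def-vol} are the pull-backs of the two projective bundles to $F_W$. They differ by a move on each component. This proves (i).

In (ii), the only flagged stratum is $X_0$, and $\{\tau=1\}$ is a section of its normal bundle.

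In (iii), flatness shows that $\cX\to\Delta$ is a submersion at the smooth points of $X_0$. Choose an nc model that is projective over $\cX$ and is an isomorphism near these points. The strict transform of $X_0$ has multiplicity one and contributes $[X_0]$. Every other $F_W$ is projective over a subvariety of the singular locus of $X_0$, so its components are Moishezon.
\end{proof}

\section{Specialization for locally Fujiki families}\label{s-fujiki}

\subsection{Parameter spaces}
Fix concentric discs $\Delta'\Subset\Delta$. In this subsection and the next, all total spaces and parameter spaces come with a Fujiki morphism to a disc containing $\overline{\Delta'}$. This disc will be shrunk finitely many times without comment.

A \emph{parameter space} is such a variety $B$, together with an uncountable set $\Sigma\subseteq\Delta'$ and \emph{marked points} $b_t\in B$ over $t\in\Sigma$, such that every proper analytic subset of $B$ contains at most countably many $b_t$. Any space with uncountably many marked points contains a parameter space: take an irreducible analytic subset of least dimension among those containing uncountably many of them.

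A \emph{refinement} of $B$ is a parameter space $B'$ with $\Sigma'\subseteq\Sigma$ and a holomorphic map $B'\to B$ over the disc sending $b'_t$ to $b_t$. The inverse image of a proper analytic subset of $B$ is a proper analytic subset of $B'$. Shrinking the disc, modifying $B$ and passing to an uncountable subset of $\Sigma$ all give refinements. In particular, we may always assume that a discrete invariant is independent of $t$.

A \emph{$B$-family} is a variety $\cM$, proper and surjective over $B$, with irreducible general fiber. We write $\cM_t$ for its fiber over $b_t$. Under a refinement, $\cM$ is replaced by the main component of its pull-back.

We use the following consequences of resolution, generic smoothness and Grauert's base change theorem. Over a dense Zariski open subset of the base, the fibers of a proper surjective morphism of varieties are reduced and have a constant number of irreducible components. A dominant generically finite meromorphic map over $B$ has the same degree as its restriction to a general fiber. Higher direct images of a vector bundle are generically locally free and generically commute with base change. Since all but countably many $b_t$ are general, irreducibility of the general fiber, inclusions of $B$-families and bimeromorphy of maps over $B$ can all be tested on the marked fibers.

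After a modification, a coherent sheaf is locally free modulo torsion. In this sense we speak of its Grassmannians and of its meromorphic sections.

\begin{lemma}\label{spread}
Let $\mathcal P\to B$ be proper, and for $t\in\Sigma$ let $Z_t$ be a closed subvariety of the fiber over $b_t$. There are a refinement $B'\to B$ and a $B'$-family $\mathcal Z\subseteq\mathcal P\times_BB'$ with $\mathcal Z_t=Z_t$ for all $t\in\Sigma'$.
\end{lemma}

\begin{proof}
By Theorem \ref{Fujiki}, uncountably many of the points $[Z_t]$ lie in one component $\mathcal D$ of the Douady space of $\mathcal P$ relative to the disc, and $\mathcal D$ is Fujiki over the disc. Choose a parameter space $B'\subseteq\mathcal D\times_\Delta B$ for the marked points $([Z_t],b_t)$. Let $\mathcal Z$ be the reduction of the pull-back of the universal subspace. By flatness, all its components dominate $B'$. Its marked fibers are irreducible and lie in $\mathcal P\times_BB'$. Hence $\mathcal Z$ is a $B'$-family contained in $\mathcal P\times_BB'$.
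\end{proof}

We refer to this as \emph{spreading} the $Z_t$, and we keep the letter $B$ for the refinement. Divisors are spread one component at a time. By spreading graphs, we see that two $B$-families with bimeromorphic marked fibers become bimeromorphic over $B$ after a refinement.

\subsection{Spreading a move}

\begin{prop}\label{spread-move}
Let $\cM$ be a $B$-family. Suppose that for each $t\in\Sigma$ there is an extension $0\to V_t\to E_t\to\cO\to0$ on a compact variety $T_t$ such that $\cM_t$ is bimeromorphic to one of $\PP(E_t)$ and $\PP(V_t\oplus\cO)$. Let $M'_t$ be the other one.

After a refinement, there is an extension $0\to\cV\to\cE\to\cO\to0$ on a $B$-family $\cT$ such that $\cM$ is bimeromorphic over $B$ to one of $\PP(\cE)$ and $\PP(\cV\oplus\cO)$, and the marked fibers of the other are bimeromorphic to the $M'_t$.
\end{prop}

\begin{proof}
We may assume that $r=\operatorname{rk}V_t$ and the direction of the move are independent of $t$. We may also assume $\dim T_t>0$, since the move is trivial otherwise. In Steps 1 and 2 we suppose that $\cM_t\sim\PP(E_t)$.

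\Step{1}{The fibration.}
The general fibers of $\cM_t\dashrightarrow T_t$ are subvarieties of $\cM_t$. By flattening, they define a generically injective meromorphic map from $T_t$ to the relative Douady space of $\cM$. For uncountably many $t$, its image lies in a fixed component $\mathcal D$. Spreading these images in $\mathcal D\times_\Delta B$ gives a $B$-family $\cT$ with $\cT_t\sim T_t$.

The reduced universal subspace over $\cT$ maps bimeromorphically onto $\cM$, because it does so on the marked fibers. After resolving, we may assume that $\cM$ and $\cT$ are smooth, with smooth marked fibers, and that a morphism $\varphi\colon\cM\to\cT$ over $B$ induces the given fibrations. Resolving again after a later refinement does not change the general fibers.

\Step{2}{The affine structure.}
For general $p\in\cT_t$, the affine functions on the corresponding fiber of $\PP(E_t)\setminus\PP(V_t)$ form a space $\mathrm{Aff}_p$ of meromorphic functions on $\varphi^{-1}(p)$. It has dimension $r+1$ and contains the constants. It is the fiber of $E_t^*$, embedded by $\lambda\mapsto\lambda/\varepsilon$. The poles of these functions are bounded by the pull-back $H_t$ of the divisor $\PP(V_t)$ to $\cM_t$.

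Spread the $H_t$ to a divisor $\mathcal H$ on $\cM$, and let $\mathcal G=\varphi_*\cO(\mathcal H)$. By generic base change, $p\mapsto\mathrm{Aff}_p$ is a meromorphic section over $\cT_t$ of the Grassmannian of $(r+1)$-planes in $\mathcal G$. Spread its graph. After a modification of $\cT$, we obtain a vector bundle $\mathcal A$ of rank $r+1$, meromorphically embedded in $\mathcal G$, whose fiber at a general point $p\in\cT_t$ is $\mathrm{Aff}_p$.

The function $1$ is a meromorphic section of $\mathcal A$, since this holds on the marked fibers. After another modification it spans a line subbundle $\mathcal L\subseteq\mathcal A$. Put $\cE=\mathcal A^*\otimes\mathcal L$, and let $\cV$ be the kernel of the natural surjection $\cE\to\cO$. On $\cT_t$, this extension is meromorphically isomorphic to the given one. Evaluation of functions defines a meromorphic map $\cM\dashrightarrow\PP(\cE)$ over $\cT$. It is bimeromorphic on the marked fibers, hence bimeromorphic. This settles the first direction.

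\Step{3}{The opposite direction.}
Suppose now that $\cM_t\sim\PP(V_t\oplus\cO)$. Apply Steps 1 and 2 to the split extension, and spread the zero sections. We obtain $\cT$ and $\cV$ such that $\cM\sim\PP(\cV\oplus\cO)$ over $B$, and $\cV_t:=\cV|_{\cT_t}$ is meromorphically isomorphic to $V_t$ on a common model. It remains to spread the extension classes.

Choose a sequence of blow-ups with smooth centers $T_t^\sharp\to\cT_t$ such that $T_t^\sharp$ dominates $T_t$. We omit pull-backs from the notation. For a suitable divisor $D_t$ on $T_t^\sharp$, the meromorphic isomorphism is a holomorphic map $V_t\to\cV_t(D_t)$. Pushing $E_t$ out along it does not change the bimeromorphic type of $\PP(E_t)$. So we may assume that $E_t$ is given by a class
\[
\xi_t\in H^1\big(T_t^\sharp,\cV_t(D_t)\big).
\]

We may also assume that $H^0(T_t^\sharp,\cV_t(D_t))=0$. Indeed, choose a finite set of points, with ideal $\mathcal I$, such that $\cV_t(D_t)\otimes\mathcal I$ has no nonzero section. The class $\xi_t$ lifts to $H^1(\cV_t(D_t)\otimes\mathcal I)$. Now blow up these points and subtract the exceptional divisors from $D_t$.

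Spread the successive centers of the blow-ups, and then the divisors $D_t$. After blowing up $\cT$ and twisting $\cV$ accordingly, we have
\[
\xi_t\in H^1(\cT_t,\cV_t),\qquad H^0(\cT_t,\cV_t)=0 .
\]
Let $\psi\colon\cT\to B$ be the projection and $\mathcal R=R^1\psi_*\cV$. Spread the points $[\xi_t:1]$ of $\PP(\mathcal R\oplus\cO)$. The $\xi_t$ then become the values of a meromorphic section $\xi$ of $\mathcal R$. After a modification of $B$, the poles of $\xi$ and the locus where $\mathcal R$ is not locally free lie in an effective Cartier divisor $\Gamma$. Replacing $\Gamma$ by a multiple, we may regard $\xi$ as a holomorphic section of $\mathcal R(\Gamma)$.

The sheaf $\psi_*\cV$ is torsion-free and generically zero, so it vanishes. The Leray spectral sequence therefore gives
\[
H^1\big(\cT,\cV(\psi^*\Gamma)\big)\cong H^0\big(B,\mathcal R(\Gamma)\big).
\]
Thus $\xi$ defines an extension $\cE$ of $\cO$ by $\cV(\psi^*\Gamma)$, which has class $\xi_t$ on $\cT_t$ for all but countably many $t$. Replacing $\cV$ by $\cV(\psi^*\Gamma)$ completes the proof.
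\end{proof}

\subsection{Proof of the dichotomy}

\begin{prop}\label{arc}
Let $\cX\to S$ and $\cY\to S$ be locally Fujiki families with $X_t\approx Y_t$ for uncountably many $t$. For every $s\in S$ there is a nonconstant holomorphic map $(\mathbb D,0)\to(S,s)$ from a disc such that $\cX\times_S\mathbb D$ and $\cY\times_S\mathbb D$ are affinely equivalent over $\mathbb D$.

If $X_t\sim Y_t$ for uncountably many $t$, they can be taken to be bimeromorphic over $\mathbb D$.
\end{prop}

\begin{proof}
Let $U$ be the set of all $t$ for which the fibers are equivalent in the sense under consideration. Let $S^*$ be the set of points all of whose neighborhoods contain uncountably many points of $U$. It is closed and nonempty. Choose discs $\Delta'\Subset\Delta$ centered at a point of $S^*$, such that both families are Fujiki over $\Delta$. We prove the conclusion for every $s\in\Delta'$. The conclusion at $s$ implies $s\in S^*$. So this will show that $S^*$ is open, hence equal to $S$, and will finish the proof.

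Start from the parameter space given by the disc and the set $U\cap\Delta'$. We may assume that the chains joining $X_t$ to $Y_t$ all have the same number of moves. Apply Proposition \ref{spread-move} once for each move, and then spread the graphs of the final bimeromorphic maps to $Y_t$. We obtain a parameter space $B$ over which the pull-backs of $\cX$ and $\cY$ are joined by a chain of moves and bimeromorphic maps. In the bimeromorphic case there are no moves.

Let $B^\circ\subseteq B$ be a dense Zariski open subset over which all the families in this chain are flat with reduced irreducible fibers, and all the bimeromorphic maps restrict to bimeromorphic maps of fibers. The map from $B$ to the disc is proper and has uncountable image, so it is surjective. Choose $b\in B$ over $s$, and remove the fiber over $s$ from $B^\circ$. As $B$ is irreducible, there is a holomorphic arc $(\mathbb D,0)\to(B,b)$ sending $\mathbb D\setminus\{0\}$ into $B^\circ$. Pulling the chain back along this arc and taking main components gives the required chain over $\mathbb D$.
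\end{proof}

\begin{thm}\label{main}
Let $\cX\to S$ and $\cY\to S$ be locally Fujiki families with $X_t\approx Y_t$ for uncountably many $t$. Let $s\in S$, and assume one of the following:
\begin{enumerate}[\rm(1)]
\item $X_s$ and $Y_s$ are smooth;
\item $X_s$ and $Y_s$ are varieties, all components of their singular loci are Moishezon, and $X_s$ is not Moishezon.
\end{enumerate}
Then $X_s\approx Y_s$.
\end{thm}

\begin{proof}
By Proposition \ref{arc} and Theorem \ref{vol}(i), we have $\Vol(\cX\times_S\mathbb D)=\Vol(\cY\times_S\mathbb D)$. The central fibers of these families are $X_s$ and $Y_s$. In case (1), Theorem \ref{vol}(ii) gives $[X_s]=[Y_s]$.

In case (2), Theorem \ref{vol}(iii) shows that $[X_s]-[Y_s]$ is a combination of Moishezon classes. By Lemma \ref{rigid}, the basis element $[X_s]$ of $\mathbf A_n$ is not one of these. So again $[X_s]=[Y_s]$.
\end{proof}

The condition on the singular loci in (2) is automatic for normal threefolds. Combining case (1) with Lemma \ref{rigid}, we obtain:

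\begin{cor}\label{cor-main}
Let $\cX\to S$ and $\cY\to S$ be smooth locally Fujiki families with $X_t\sim Y_t$ for uncountably many $t$. Then $X_s\sim Y_s$ whenever $X_s$ is Moishezon, or is not ruled, or has dimension at most two. In particular, for two smooth locally Moishezon families, the set $\{t\in S:X_t\sim Y_t\}$ is at most countable or equal to $S$.
\end{cor}

\section{Failure of specialization for K\"ahler families}\label{s-sharp}

Every move occurs as a smooth specialization. Given \eqref{ext} on a compact manifold $T$, define a vector bundle on $T\times\CC$ by
\[
\cE=\{(e,c)\in E\oplus\cO:\ \varepsilon(e)=tc\}.
\]
The projection $\cE\to E$ is an isomorphism for $t\neq0$, while $\cE|_{t=0}=V\oplus\cO$. Over the unit disc, the smooth families
\begin{equation}\label{deg}
\cX=\PP(\cE)|_{T\times\Delta},\qquad \cY=\PP(E)\times\Delta
\end{equation}
are therefore bimeromorphic over $\Delta$ and isomorphic over $\Delta\setminus\{0\}$. Their central fibers are $\PP(V\oplus\cO)$ and $\PP(E)$. If $T$ is K\"ahler, so are both total spaces.

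\begin{prop}\label{finest}
Let $\equiv$ be an equivalence relation on compact manifolds of class $\mathcal C$ that is implied by $\sim$. Suppose that for any two smooth K\"ahler families over $\Delta$, the set $\{t:X_t\equiv Y_t\}$ is at most countable or equal to $\Delta$. Then $M\approx M'$ implies $M\equiv M'$.
\end{prop}

\begin{proof}
If one side of a move is in class $\mathcal C$, then so are $T$ and the other side. By \cite{Va89} we may replace $T$ by a K\"ahler modification. The families \eqref{deg} have isomorphic fibers for $t\neq0$, so $\PP(V\oplus\cO)\equiv\PP(E)$.
\end{proof}

\begin{ex}\label{counter}
Let $n\geq3$, and let $T$ be a complex torus of dimension $n-1$ containing no hypersurface; a very general torus has this property. Since $H^1(T,\cO)\neq0$, there is a non-split extension \eqref{ext} with $V=\cO$. The K\"ahler families \eqref{deg} have central fibers
\[
X_0=T\times\PP^1,\qquad Y_0=\PP(E).
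\]

We claim that $\PP(V)\cong T$ is the only prime divisor of $Y_0$. Any other prime divisor $H$ is disjoint from $\PP(V)$, because $T$ has no hypersurface. So $H$ is a compact hypersurface in the affine line bundle $\varepsilon^{-1}(1)$, and $H\to T$ is finite and surjective. The barycenters of its fibers, counted with multiplicities, form a holomorphic section of $\varepsilon^{-1}(1)$. This splits the extension, a contradiction.

Hence $Y_0$ has algebraic dimension $0$, whereas $X_0$ has algebraic dimension $1$. They are not bimeromorphic, and they do not become so after multiplication by a projective space.
\end{ex}

This completes the proof of Theorem \ref{intro-main}. In dimension three, affine equivalence has a simple description.

\begin{prop}\label{threefolds}
Let $M$ and $M'$ be compact threefolds that are affinely equivalent but not bimeromorphic. Then $M\sim\PP(E)$ and $M'\sim\PP(E')$, where $E$ and $E'$ are extensions of $\cO$ by line bundles $L$ and $L'$ on non-Moishezon surfaces, and $\PP(L\oplus\cO)\sim\PP(L'\oplus\cO)$.
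\end{prop}

\begin{proof}
By Lemma \ref{rigid}, no member of a chain from $M$ to $M'$ is Moishezon. So in each nontrivial move, $T$ is a non-Moishezon surface, which we may take smooth, and $V$ is a line bundle. It suffices to show that the bimeromorphic type of $\PP(V\oplus\cO)$ depends only on that of $\PP(E)$, for it is then constant along the chain.

The surface $T$ has only finitely many curves, or all its curves lie in the fibers of an elliptic fibration. So it is not covered by rational curves, and a bimeromorphic map between two such $\PP^1$-bundles respects the rulings. If it matches the two sections at infinity, it induces a meromorphic isomorphism of their normal bundles, and hence of the bundles $V$. If it does not, each affine bundle has a meromorphic section, and then each $\PP(V\oplus\cO)$ is bimeromorphic to $\PP(E)$.
\end{proof}

\begin{rem}
The Fujiki hypothesis cannot be dropped from Theorem \ref{main}, although Theorem \ref{vol} does not need it. The classical Hopf surfaces defined by the contractions $(z,w)\mapsto(z/2+tw,\,w/2)$ are all isomorphic for $t\neq0$, with algebraic dimension $0$. The surface with $t=0$ has algebraic dimension $1$. By Lemma \ref{rigid}, it is not affinely equivalent to the others.
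\end{rem}

\section{Fiberwise bimeromorphism for families of rational manifolds}\label{s-fib}

The idea of trivializing a family by adding variables goes back to T. Asanuma's work on affine fibrations \cite{As87}. J. Banecki \cite{Ba25} has a related stabilization result for uniform rationality. We need only one extra variable, thanks to the following theorem of M. Mella--E. Polastri.

\begin{thm}[{\cite{MP09}}]\label{MP}
Let $Z,Z'\subseteq\PP^m$ be birational algebraic varieties of codimension at least two. There is a Cremona transformation of $\PP^m$ that is an isomorphism at the generic point of $Z$ and sends it to the generic point of $Z'$.
\end{thm}

Below, a bar denotes the residue class for a valuation. The \emph{Gauss extension} of a valuation $v$ from $F$ to $F(u)$ is given by $v(\sum f_iu^i)=\min v(f_i)$.

\begin{prop}\label{valuation}
Let $\CC(t)\subseteq K\subseteq\CC((t))$ be a field, and let $F=K(x_1,\dots,x_n)$ be purely transcendental, $n\geq1$. Let $v\colon F^*\to\mathbb Z$ extend the $t$-adic valuation. Assume that its residue field $k$ is purely transcendental of degree $n$ over $\CC$. Then, for the Gauss extension, there are $n+1$ units of the valuation ring that generate $F(u)$ over $K$ and whose residues generate $k(\bar u)$ over $\CC$.
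\end{prop}

\begin{proof}
\Step{1}{Choice of $n-1$ coordinates.}
Adjoining a variable raises the transcendence degree of the residue field by at most one. So for every $d$, the residue field of $K(x_1,\dots,x_d)$ has transcendence degree $d$ over $\CC$.

Suppose that $x_1,\dots,x_d$ are units with algebraically independent residues, where $d\leq n-2$. Choose a unit $g\in K(x_1,\dots,x_{d+1})$ whose residue is transcendental over $\CC(\bar x_1,\dots,\bar x_d)$. Replace $x_{d+2}$ by $g+t^Nx_{d+2}$ with $N\gg0$, and exchange it with $x_{d+1}$. By induction, we may assume that the residues of $x=(x_1,\dots,x_{n-1})$ are algebraically independent. Put $y=x_n$. Multiplying by a power of $t$, we may assume $v(y)\geq1$.

\Step{2}{Use of the extra variable.}
Choose a coefficient field containing $\CC(x)$ in the completion of $F$. The completions of $F$ and $F(u)$ are then $k((t))$ and $k(u)((t))$. Let $k'=\CC(x)(\alpha)$ be the algebraic closure of $\CC(x)$ in $k$.

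Not all coefficients of the series $y$ lie in $k'$, since otherwise $F\subseteq k'((t))$. Hence
\[
y=y_0+t^az,\qquad a\geq1,\quad y_0\in t\,k'[t],
\]
where $z$ is a unit and $\bar z$ is transcendental over $k'$. Thus $v$ is the Gauss valuation on $k'((t))(z)$. This field contains $F$, so $k=k'(\bar z)$.

Since $F$ is dense in its completion, there is $h\in F$ with $v(h-\alpha)>a$. Put $u'=h+t^au$. Then $F(u)=K(x,y,u')$, and
\begin{equation}\label{residues}
\frac{y-y_0}{t^a}\quad\text{and}\quad\frac{u'-\alpha}{t^a}\qquad\text{have residues }\bar z\text{ and }\bar u .
\end{equation}

\Step{3}{A Cremona transformation.}
The center of $v$ on $\mathbb A^{n+1}=\operatorname{Spec}\CC[x,y,u']$ is a subvariety $Z$ of codimension two, with function field $k'$. Let $R\subseteq F(u)$ be the local ring of $\mathbb A^{n+1}$ at $Z$.

The variety $Z\times\mathbb A^2$ is rational, because $k'(\bar z)=k$ is. After a translation of $\mathbb A^2$, a birational map $Z\times\mathbb A^2\dashrightarrow\mathbb A^{n+1}$ is an isomorphism at the generic point of $Z\times\{0\}$. By Theorem \ref{MP}, $R$ is isomorphic to the local ring of $Z\times\mathbb A^2$ at $Z\times\{0\}$. In other words,
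\[
R=k''[y_1,y_2]_{(y_1,y_2)}
\]
for some elements $y_1,y_2$ and a subfield $k''\supseteq\CC$ that maps isomorphically onto the residue field $k'$.

\Step{4}{Comparison of the two coordinate systems.}
Let $\Lambda=\widehat R[[t]]$. It has a local homomorphism to $k(u)[[t]]$, and it has two descriptions:
\[
\Lambda=k'[[t,y,u'-\alpha]]=k''[[t,y_1,y_2]].
\]
In the first, $k'$ is the unique coefficient field of $\widehat R$ containing $\CC(x)$. By the uniqueness in Hensel's lemma, it maps to the field $k'$ of Step 2.

Let $I=(y-y_0,\,u'-\alpha)\subseteq\Lambda$. Then $\Lambda/I$ is a complete discrete valuation ring with uniformizer $t$ and coefficient field $k''$. So there are $q_1,q_2\in t\,k''[[t]]$ with $y_i-q_i\in I$. These two elements generate $I$, since the quotient by them is already $k''[[t]]$. Both pairs are minimal systems of generators of $I$, so they differ by a matrix in $\operatorname{GL}_2(\Lambda)$.

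Let $p_i\in k''[t]$ be the truncation of $q_i$ modulo $t^{a+1}$, and put
\[
w_i=(y_i-p_i)/t^a\in F(u).
\]
By \eqref{residues}, the pair $(\bar w_1,\bar w_2)$ is obtained from $(\bar z,\bar u)$ by a matrix in $\operatorname{GL}_2(k')$. So the subfield $k''(w_1,w_2)$ lies in the valuation ring and maps isomorphically onto $k(\bar u)$. Together with $K$ it generates $F(u)$. It is purely transcendental of degree $n+1$ over $\CC$, and any $n+1$ generators of it have the required properties.
\end{proof}

\begin{thm}\label{fiberwise}
Let $\cX\to\Delta$ be a family that is bimeromorphic to $\PP^n\times\Delta$ over $\Delta$. Assume that $X_0$ is a rational variety. Then, after shrinking $\Delta$ around $0$, the family $\cX\times\PP^1$ is fiberwise bimeromorphic to $\PP^{n+1}\times\Delta$.
\end{thm}

\begin{proof}
We may assume $n\geq1$. Let $K$ be the field of convergent Laurent series. The field $F$ of germs along $X_0$ of meromorphic functions on $\cX$ is the corresponding field for $\PP^n\times\Delta$, namely $K(x_1,\dots,x_n)$. Let $v$ be the order of vanishing along $X_0$. As $X_0$ is reduced, $v(t)=1$.

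The residue field of $v$ is the whole function field of $X_0$. Indeed, over a smaller disc, $\cX$ is dominated by a blow-up of $\PP^n\times\Delta$, which embeds in some $\PP^N\times\Delta$. The function field of the strict transform of $X_0$ is generated by ratios of homogeneous coordinates, and these belong to $F$.

Let $u$ be a coordinate on $\PP^1$. The functions given by Proposition \ref{valuation} define a meromorphic map $\cX\times\PP^1\dashrightarrow\PP^{n+1}\times\Delta$ over a smaller disc. It is bimeromorphic because they generate $F(u)$ over $K$. Its restriction to $X_0\times\PP^1$ is given by their residues, so it is bimeromorphic too. Finally, a bimeromorphic map over $\Delta$ restricts to a bimeromorphic map on every fiber outside a discrete set, so it remains only to shrink $\Delta$.
\end{proof}

\begin{cor}\label{cor-fib}
Let $\cX\to S$ be a smooth locally Moishezon family of $n$-folds with uncountably many rational fibers. For every $s\in S$ there is a nonconstant holomorphic map $(\Delta,0)\to(S,s)$ such that $(\cX\times_S\Delta)\times\PP^1$ is fiberwise bimeromorphic to $\PP^{n+1}\times\Delta$.
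\end{cor}

\begin{proof}
Take $\cY=\PP^n\times S$. By Corollary \ref{cor-main}, the fiber $X_s$ is rational. By Proposition \ref{arc}, some base change $\cX\times_S\Delta$ centered at $s$ is bimeromorphic to $\PP^n\times\Delta$ over $\Delta$. Now apply Theorem \ref{fiberwise}.
\end{proof}

In the terminology of \cite{CRT25}, the family $\cX\times\PP^1\to S$ is locally strongly bimeromorphically isotrivial.

\end{document}
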